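\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{algo}{Algorithm}
\renewcommand{\theassumption}{A.\arabic{assumption}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\eps}{\varepsilon}

\title{Circulation inclusions: A path-following generalized Newton method for linear exchange markets in $\widetilde O(m\sqrt n)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

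\begin{document}
\maketitle

\begin{abstract}
We study the computation of high-accuracy equilibria in the linear exchange (Arrow--Debreu) market.
We write the equilibrium conditions as an inclusion whose operator is neither a gradient nor monotone.
We show that, after a homogeneous modification of the barrier, its linearization is monotone at every point where money is conserved.
The Newton systems are then Eulerian Laplacian systems, which can be solved in nearly linear time.
This leads to a randomized inexact path-following method.
For a market with $n$ agents and goods and $m$ nonzero utilities and endowments, it computes an $\eps$-equilibrium in $O(m\sqrt n\log^{O(1)}(m/\eps))$ operations, whatever the magnitudes of the data.
The best previous bound known to us is the $O(n^4\log(1/\eps))$ bound of Ye.
Up to logarithms, the new bound is $n^{2.5}$ for dense markets and $n^{1.5}$ for sparse ones.
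\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Problem statement}
A linear exchange market consists of a set $I$ of agents and a set $G$ of divisible goods, with one unit of each good.
Agent $i$ owns $w_{ij}\ge0$ units of good $j$, where $\sum_iw_{ij}=1$, and gains utility $u_{ij}\geq 0$ per unit of good $j$.
Every agent values at least one good.
We put $n:=|I|+|G|$ and let $m\ge n$ be the total number of nonzero entries of $u$ and $w$.

\begin{definition}\label{de:eq}
Let $\eps\in(0,1)$. Prices $p>0$ and an allocation $x\ge0$ form an \emph{$\eps$-equilibrium} if, for all goods $j$ and agents $i$,
\[
\sum_ix_{ij}\le1,\qquad \ip{p,x_i}\le\ip{p,w_i},\qquad
\ip{u_i,x_i}\ge(1-\eps)\max\{\ip{u_i,x'}\mid x'\ge0,\ \ip{p,x'}\le\ip{p,w_i}\}.
\]
\end{definition}

Thus supplies and budgets are respected exactly, and each agent is nearly optimal.
It follows that the unsold goods are worth at most $\eps\norm{p}_1$.
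This is the usual weak notion of approximate equilibrium (\emph{cf.}~\cite{CPV}).
Giving away the unsold goods yields the notion used in \cite{Ye}, up to a scaling of the allocation.

Let $y_{ij}$ be the money that agent $i$ spends on good $j$, and let $\beta_i$ be the price she pays for one unit of utility.
The exact equilibrium conditions are (\emph{cf.}~\cite{Eaves})
\[
\sum_jy_{ij}=\ip{p,w_i},\qquad \sum_iy_{ij}=p_j,\qquad 0\le y_{ij}\ \perp\ \ln\frac{p_j}{u_{ij}\beta_i}\ge0 ,
\]
where only pairs with $u_{ij}>0$ carry money.
In the variables $\zeta:=(\ln\beta,\ln p)$ they read
\begin{equation}\label{eq:incl}
0\in\Ac(\zeta)+\Nc_{\Zc}(\zeta),\qquad \Ac_i(\zeta):=-\ip{p,w_i},\quad \Ac_j(\zeta):=p_j,
\end{equation}
where $\Nc_\Zc$ is the normal cone of the polyhedron $\Zc:=\{\zeta\mid\zeta_j-\zeta_i\ge\ln u_{ij}\text{ whenever }u_{ij}>0\}$.

Tran-Dinh, Sun and Lu \cite{TSL} solve inclusions of the form \eqref{eq:incl} with a monotone $\Ac$ by following a barrier path.
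Their key idea is that monotonicity alone bounds the Newton step in the local norm of the barrier.
The operator may be large and nonsymmetric, and no objective function is needed.
We use this idea to work on \eqref{eq:incl} directly, without passing to a convex program.

The operator in \eqref{eq:incl} is not monotone, so the theorems of \cite{TSL} do not apply as they stand.
We therefore multiply each barrier term by a price, so that all money flows become homogeneous of degree one.
Wherever money is conserved, the Jacobian is then the Laplacian of an Eulerian graph.
Such a matrix is monotone, and systems in it can be solved in nearly linear time.

\subsection{Two fundamental special cases}
\paragraph{Fisher markets.}
Suppose that the buyers own only money, and that one seller owns the other goods and wants only money.
This case is a convex network flow problem \cite{Shm}, and such problems can be solved in almost-linear time \cite{CKLPPS}.
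It includes fractional bipartite matching.

\paragraph{Markov chains.}
Given a stochastic matrix $Q$, take one good for each state.
For each transition $j\to k$, take an agent who owns $Q_{jk}$ units of good $j$ and wants only good $k$.
Equilibrium prices are stationary measures of $Q$, which are computed by directed Laplacian solvers \cite{CKPPSV,CKKPPRS}.

\medskip
Each special case thus has fast graph algorithms.
The general market combines the two, and to our knowledge no such algorithm has been found for it.
Even for $m=O(n)$, we know of no subquadratic method with polylogarithmic dependence on $1/\eps$.

\subsection{Our contributions}
We count arithmetic operations and comparisons on real numbers, including evaluations of $\exp$ and $\ln$.

\begin{theorem}\label{th:main}
For every linear exchange market and every $\eps\in(0,1)$, Algorithm~\ref{alg:market} computes an $\eps$-equilibrium with probability at least $1-\eps/m$ in
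$O\big(m\sqrt n\,\log^{O(1)}(m/\eps)\big)$ operations.
It performs $O\big(\sqrt n\,\log^{O(1)}(m)\log^2(m/\eps)\big)$ Newton steps.
\end{theorem}

The result has three components.
\begin{itemize}
\item[(a)] (\emph{Theory}) We introduce a class of circulation inclusions whose linearization is monotone at every interior feasible point.
\item[(b)] (\emph{Algorithm and convergence}) We give an inexact path-following method that solves such an inclusion inside a small box of prices. It takes $\widetilde O(\sqrt n)$ steps of nearly linear cost.
\item[(c)] (\emph{Globalization}) We raise a uniform price cap geometrically. A comparison principle shows that polylogarithmically many boxes suffice.
\end{itemize}
The theorem assumes neither irreducibility of the market nor the existence of an exact equilibrium.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects facts on Laplacians and leverage scores.
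Section~\ref{sec:newton} develops the path-following method, and Section~\ref{sec:market} applies it to the market.
Section~\ref{sec:disc} discusses earlier work.
The technical proofs are in Section~\ref{sec:app}.

\section{Preliminaries: circulations, monotonicity and leverage scores}\label{sec:prelim}

\subsection{Basic definitions}
An arc $e$ has tail $e^-$ and head $e^+$, and parallel arcs are allowed.
For a node vector $d$ we put $\Delta_ed:=d_{e^-}-d_{e^+}$.
For an arc vector $f$, the vector $\dv f$ lists the net outflows of the nodes, so that $\ip{d,\dv f}=\sum_ef_e\Delta_ed$.
We call $f$ a circulation if $\dv f=0$.
Products, quotients and functions of vectors are taken entrywise.
For $\pi>0$ we write $\ip{g,h}_\pi:=\sum_e\pi_eg_eh_e$ and $\norm{h}_\pi:=\ip{h,h}_\pi^{1/2}$.

Throughout, we use the parameters
\begin{equation}\label{eq:par}
\varphi:=\frac{c_0}{\ln(3m)},\qquad \kappa:=\varphi^2,\qquad\lambda:=\varphi^6,
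\end{equation}
where $c_0>0$ is a sufficiently small absolute constant.
In estimates such as $O(\varphi^2)$ or $O(\lambda)$, the hidden constants are absolute and do not depend on $c_0$.

\subsection{Eulerian Laplacians as monotone operators}
Arc weights $F>0$ define the directed Laplacian $L_Fd:=\dv\big((F_ed_{e^-})_e\big)$.
It is called Eulerian if $F$ is a circulation.
In that case $L_F\one=0$ and $\sum_eF_e(d_{e^-}^2-d_{e^+}^2)=0$, whence
\begin{equation}\label{eq:mono}
\ip{d,L_Fd}=\sum_eF_ed_{e^-}\Delta_ed=\tfrac12\sum_eF_e(\Delta_ed)^2\ge0 .
\end{equation}
So an Eulerian Laplacian $L$ is monotone, and $\norm{d}_L:=\ip{d,Ld}^{1/2}$ is a seminorm.
If the graph is strongly connected and $b\perp\one$, then $Ld=b$ has a solution, unique up to adding a constant.

\subsection{Leverage scores and fast solvers}
Consider a connected undirected graph with conductances $c>0$.
The leverage score of an edge is its conductance times its effective resistance:
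\begin{equation}\label{eq:lev}
\sigma_e(c):=\max_{d\text{ nonconstant}}\frac{c_e(\Delta_ed)^2}{\sum_fc_f(\Delta_fd)^2}.
\end{equation}
Let $B$ be the incidence matrix with one node deleted, and let $C:=\operatorname{diag}(c)$.
Then $\sigma$ is the diagonal of the orthogonal projector $\Pi:=C^{1/2}B(B^\top CB)^{-1}B^\top C^{1/2}$.
Hence $\sigma_e\le1$, and $\sum_e\sigma_e$ is the number of nodes minus one. Moreover,
\begin{equation}\label{eq:levfacts}
\sum_f\Pi_{ef}^2=\sigma_e,\qquad\Pi_{ef}^2\le\sigma_e\sigma_f,\qquad
\frac{\partial\sigma_e}{\partial\ln c_f}=\sigma_e[e=f]-\Pi_{ef}^2 .
\end{equation}

We use the following two published results.

\begin{proposition}[\cite{CKKPPRS,SS}]\label{pr:solve}
Let a graph have $k$ arcs, with weights whose ratios are at most $W$, and let $\delta,\delta'\in(0,1/2)$.
Each task below can be done with probability at least $1-\delta'$.
\begin{itemize}
\item[\rm(a)] Suppose the graph is strongly connected and Eulerian, with Laplacian $L$, and $Ld=b$. Given $b$, find $\tilde d$ with $\norm{\tilde d-d}_L\le\delta\norm{d}_L$, in $k\log^{O(1)}(kW/(\delta\delta'))$ operations.
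\item[\rm(b)] Suppose the graph is connected and undirected. Find $\tilde\sigma$ with $\norm{\ln\tilde\sigma-\ln\sigma}_\infty\le\delta$, in $k\delta^{-2}\log^{O(1)}(kW/(\delta\delta'))$ operations.
\end{itemize}
\end{proposition}

The failure probability $\delta'$ is obtained by repetition.
In (b) one takes entrywise medians.
In (a) one keeps the candidate with the smallest residual, whose norm is equivalent to the $L$-norm of the error up to a factor $(kW)^{O(1)}$.

\section{A generalized Newton method for circulation inclusions}\label{sec:newton}

\subsection{Fundamental assumption and the central path}
Consider a network on $V\cup\{o\}$, where $|V|=n$.
Each node has a potential $z_v>0$, and the root has $z_o=1$.
There are two kinds of arcs.
\begin{itemize}
\item A \emph{proportional arc} $e$ has a rate $k_e>0$ and carries the flow $F_e=k_ez_{e^-}$.
\item A \emph{switch} $e\in\Sc$ has a threshold $\gamma_e>0$ and a slack $s_e:=\ln\big(z_{e^+}/(\gamma_ez_{e^-})\big)$. It carries a variable flow $F_e=y_e$.
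\end{itemize}
The \emph{circulation inclusion} asks for $(z,y)$ such that $F$ is a circulation and $0\le y\perp s\ge0$.
Problem \eqref{eq:incl} is of this type.
A pair $(z,y)$ is \emph{interior} if $F$ is a circulation, $y>0$ and $s>0$.
We fix a reference point $z^0$ and write $q:=z/z^0$, with $q_o=1$.

\begin{assumption}\label{as:A}
\begin{itemize}
\item[(a)] Each $v\in V$ has a \emph{floor} switch $o\to v$ with slack $4\kappa+\ln q_v$, and a \emph{ceiling} switch $v\to o$ with slack $4\kappa-\ln q_v$.
\item[(b)] There are at most $m$ other switches, called \emph{ordinary}, where $m\ge n$. Their slacks at $z^0$ lie in $[\kappa,9\kappa]$.
\item[(c)] There are $O(m)$ proportional arcs. Whenever $s>0$, their total flow is at most a given number $\Phi\ge1$.
\end{itemize}
\end{assumption}
At an interior pair we thus have $\norm{\ln q}_\infty<4\kappa$ and $s<17\kappa\le1$.

\paragraph{Initial point.}
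Put $f_e:=1/m$ on the ordinary switches.
On the floor of $v$, let $f$ be $\varphi^{-5}$ plus the total value of $f$ on the ordinary switches leaving $v$.
On the ceiling of $v$, let $f$ be $\varphi^{-5}$ plus the total on those entering $v$.
Then $f$ is a circulation.

Start from the switch flows $(\Phi/\kappa)f$.
At each $v\in V$, cancel the imbalance of the proportional arcs at $z^0$ by adding flow to the floor or to the ceiling.
Call the result $y^0$; the pair $(z^0,y^0)$ is interior.
With $s^0$ the slacks at $z^0$, define
\[
t_0:=\Phi,\qquad\omega:=y^0s^0/t_0,\qquad\nu:=n+\sum_{e\in\Sc}\omega_e .
\]

\paragraph{The central path.}
For an interior pair and a penalty parameter $t>0$, define on $\Sc$
\begin{equation}\label{eq:chi}
\hat y_e:=\frac{y_e}{q_{e^-}},\qquad c:=\hat y^{1-\varphi}s^{-1-\varphi},\qquad
\tau:=\sigma(c)+\omega,\qquad\chi:=\ln\frac{\hat ys}{t\tau}.
\end{equation}
The leverage scores are taken in the undirected graph with edge set $\Sc$.
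The central path is given by $\chi=0$, that is, $y_e=t\tau_eq_{e^-}/s_e$.
Without the factor $q_{e^-}$, this would be the path of a weighted logarithmic barrier.
With it, and with $\tau$ frozen, every flow is homogeneous of degree one in the potentials.

We measure steps in the local norm
\[
\tn{h}:=\max\big\{\norm{h}_\infty,\ \varphi^{-2}\norm{h}_\pi\big\},\qquad\pi:=ys/t .
\]
We call $(z,y,t)$ \emph{centered} if $(z,y)$ is interior and $\norm{\chi}_\infty\le\kappa$.

\begin{lemma}\label{le:init}
We have $\omega\ge1/m$ on all switches and $\omega\ge\varphi^{-5}$ on floors and ceilings.
Also $\nu\le20n\varphi^{-5}$ and $(m\nu)^\varphi\le2$.
At $(z^0,y^0,t_0)$ we have $\norm{\chi}_\infty\le64\varphi^5$.
\end{lemma}

Since $\sum_e\tau_e=\nu$ and $\pi_e=q_{e^-}\exp(\chi_e)\tau_e$, every centered point satisfies
\begin{equation}\label{eq:cent}
\norm{\ln(\pi/\tau)}_\infty\le5\kappa,\qquad\pi\ge\frac1{2m},\qquad\ip{y,s}=t\sum_e\pi_e\le2t\nu,\qquad\tn{\one}\le2\varphi^{-2}\sqrt\nu .
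\end{equation}

\subsection{The inexact generalized Newton scheme}
Let $h\in\R^\Sc$ be a desired change of $\chi$.
For a relative change $d$ of the potentials with $d_o=0$, put
\begin{equation}\label{eq:xi}
\xi(d):=-\frac{\Delta d}{s},\qquad\alpha(d):=(1+\varphi)\Big(h-\frac{\xi(d)}{1-\varphi}\Big).
\end{equation}
To first order, $\xi(d)$ is the relative change of $s$.
We take $\alpha(d)$ as the relative change of $\hat y$.
For $\varphi=0$, \eqref{eq:xi} would be the usual Newton equation $\alpha+\xi=h$.

Conservation of flow requires
\begin{equation}\label{eq:cons}
L_Fd+\dv\big(y\,\alpha(d)\big)=0 .
\end{equation}
This is a linear system $Ld=b$ with $b:=-(1+\varphi)\dv(yh)$.
Here $L$ is the Laplacian of the graph that has all arcs of the network, with weights $F$, and for each switch $e$ two further opposite arcs of weight $\frac{1+\varphi}{1-\varphi}\,y_e/s_e$.
This graph is Eulerian and strongly connected.
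Let $H$ be its total weight.

\begin{lemma}\label{le:dir}
At a centered point, every $d$ with $d_o=0$ satisfies
\begin{equation}\label{eq:sup}
\norm{d}_\infty\le\norm{\xi(d)}_\infty\le2\norm{\xi(d)}_\pi,\qquad t\norm{\xi(d)}_\pi^2\le\norm{d}_L^2 .
\end{equation}
Let $d$ solve \eqref{eq:cons}, and put $A:=\alpha(d)/(1+\varphi)$ and $\Xi:=\xi(d)/(1-\varphi)$. Then $A+\Xi=h$ and
\begin{equation}\label{eq:firm}
\max\{\norm{A}_\pi,\norm{\Xi}_\pi,\norm{A-\Xi}_\pi\}\le\norm{h}_\pi,\qquad\norm{d}_L^2\le t\norm{h}_\pi^2 .
\end{equation}
\end{lemma}

Estimate \eqref{eq:firm} is the counterpart of the nonexpansiveness of the scaled resolvent in \cite{TSL}.
The proportional flows do not appear in it, although they may be far larger than $t$.

One step of the scheme computes $\tilde d$ with $\tilde d_o=0$ and $\norm{\tilde d-d}_L\le\delta\norm{d}_L$, where $\delta:=\varphi^{15}t/H$.
It then sets
\begin{equation}\label{eq:GN}
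\left\{\begin{aligned}
z^+&:=(1+\tilde d)\,z,\\
y_e^+&:=\big(1+\tilde d_{e^-}+\alpha_e(\tilde d)\big)y_e+R_e,\\
t^+&:=t\exp(-\varphi^{10}/\sqrt\nu).
\end{aligned}\right.\tag{GN}
\end{equation}
Here $R_e:=(L\tilde d-b)_v$ if $e$ is the floor of $v$, and $R_e:=0$ otherwise.
This correction restores exact conservation, so that the next system is again Eulerian.

\subsection{A key estimate}
The weights $\tau$ move during a step.
The next result shows that their movement undoes at most a fraction $1-\varphi/2$ of the step length.

\begin{theorem}\label{th:key}
Let $(z,y,t)$ be centered and $\tn{h}\le\lambda$.
Then the pair $(z^+,y^+)$ given by \eqref{eq:GN} is interior.
If $\chi^+$ is defined by \eqref{eq:chi} at $(z^+,y^+,t^+)$, then, in the local norm at $(z,y,t)$,
\begin{equation}\label{eq:key}
\tn{\chi^+-\chi-h}\le(1-\varphi/2)\lambda .
\end{equation}
\end{theorem}

\subsection{The path-following method and its worst-case iteration-complexity}

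\begin{algo}[\emph{Path-following in one box}]\label{alg:box}
The input is a network satisfying Assumption~\ref{as:A} and a tolerance $\eta\in(0,1)$.
Start at $(z^0,y^0,t_0)$. While $2t\nu>\eta$, do the following.
\begin{enumerate}
\item Compute $\tilde\sigma$ with $\norm{\ln\tilde\sigma-\ln\sigma(c)}_\infty\le\lambda$. Define $\tilde\chi$ by \eqref{eq:chi} with $\tilde\sigma$ in place of $\sigma(c)$.
\item Put $\Gamma:=\sinh(\varphi^{-4}\tilde\chi)$. Let $h$ minimize $\ip{\Gamma,h}$ subject to $\tn{h}\le\lambda$.
\item Update $(z,y,t)$ by \eqref{eq:GN}.
\end{enumerate}
\end{algo}

The minimizer in Step~2 is $h_e=-\operatorname{sign}(\Gamma_e)\min\{\lambda,\rho|\Gamma_e|/\pi_e\}$, where $\rho\in(0,\infty]$ is as large as the constraint on $\norm{h}_\pi$ allows.
It is found by sorting, in $O(m\log m)$ operations.

\begin{theorem}\label{th:box}
All iterates of Algorithm~\ref{alg:box} are centered.
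The algorithm stops after $O\big(\varphi^{-13}\sqrt n\ln(m\Phi/\eta)\big)$ steps, at an interior pair with $\ip{y,s}\le\eta$.
Throughout, the numbers $t$, $\delta$, $y_e$, $s_e$, $c_e$ and their reciprocals are at most $(m\Phi/\eta)^{O(1)}$.
\end{theorem}

\section{The path-following algorithm for exchange markets}\label{sec:market}

\subsection{An auxiliary market with capped prices}
Put $V:=I\cup G$ and $z:=(\beta,p)$, and set
\[
\theta:=\frac\eps2,\qquad\eta:=\frac{\eps\kappa^2}{20n},\qquad
a_{ij}:=\begin{cases}(1-\theta)w_{ij}&\text{if }w_{ij}\ge\theta/(8n),\\0&\text{otherwise,}\end{cases}
\qquad\theta_j:=1-\sum_ia_{ij}\ge\theta .
\]
We modify the market in three ways.
Every node receives one unit of money from outside.
The fraction $\theta_j$ of the revenue of good $j$ is taxed away.
Finally, prices are capped at $P$, and an amount $\ell_j$ of excess money may be discarded at a good whose price is at the cap.

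\begin{definition}\label{de:state}
A \emph{state at cap $P$} is a tuple $X=(z,y,\ell,r)$ with $z>0$, $y\ge0$, $\ell\ge0$ and $r\in\R^V$ such that
\begin{equation}\label{eq:bal}
\sum_jy_{ij}=1+\sum_ja_{ij}p_j+r_i\quad(i\in I),\qquad p_j+\ell_j=1+\sum_iy_{ij}+r_j\quad(j\in G).
\end{equation}
Here $y$ is indexed by the pairs with $u_{ij}>0$.
We also require $s_{ij}:=\ln(p_j/(u_{ij}\beta_i))\ge0$ for these pairs, and $p_j\le P$ for all $j$.
The \emph{gap} of $X$ is $\sum_{i,j}y_{ij}s_{ij}+\sum_j\ell_j\ln(P/p_j)$.
The state is \emph{accurate} if its gap is at most $\eta$ and $\norm{r}_1\le\eta/\kappa$.
\end{definition}

An accurate state at cap $1$ is explicit.
Take $p=\one$, $\beta_i=1/\max_ju_{ij}$ and $r=0$.
Let each agent spend all her money on a good that attains this maximum, and put $\ell_j=\sum_iy_{ij}$.

\subsection{Raising the cap}
The next lemma says that potentials rise little faster than the cap.
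We write $r^+$ and $r^-$ for the positive and negative parts of $r$.

\begin{lemma}\label{le:comp}
Let $X$ and $X'$ be states at caps $P$ and $P'$, each with gap at most $\eta$.
Let $\mu\in[0,\kappa]$ satisfy $P'\le e^\mu P$, and put $T:=\{v\mid z'_v>e^\mu z_v\}$.
If
\[
\sum_{v\in T}(r'_v)^+\le\eta/\kappa\qquad\text{and}\qquad\sum_{v\in T}r_v^-\le\eta/\kappa,
\]
then $z'\le e^{\mu+\kappa}z$.
\end{lemma}

Given an accurate state $\bar X$ at cap $\bar P\ge1$, put $P:=e^\kappa\bar P$ and $z^0:=(e^{-\kappa}\bar\beta,\bar p)$.
We build the following network.
\begin{itemize}
\item The proportional arcs are $o\to v$ with rate $1$, $j\to i$ with rate $a_{ij}$ when $a_{ij}>0$, and $j\to o$ with rate $\theta_j$.
\item The candidate switches are $i\to j$ with slack $s_{ij}$ and flow $y_{ij}$, and $j\to o$ with slack $\ln(P/p_j)$ and flow $\ell_j$. Each has slack at least $\kappa$ at $z^0$. Those with slack at most $9\kappa$ at $z^0$ are the ordinary switches. The others are omitted and given zero flow.
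\item Each node of $V$ has a floor and a ceiling.
\end{itemize}
An omitted switch has positive slack throughout the box $\norm{\ln q}_\infty<4\kappa$.
Assumption~\ref{as:A} therefore holds with $\Phi:=2nP$.
Every interior pair defines a state at cap $P$, in which $r_v$ is the floor flow of $v$ minus its ceiling flow.

\begin{lemma}\label{le:stage}
On this network, with tolerance $\eta$, Algorithm~\ref{alg:box} returns an accurate state at cap $P$.
\end{lemma}

\subsection{Equilibrium recovery and the overall complexity}

\begin{lemma}\label{le:rec}
Let $X$ be an accurate state at a cap $P\ge12n/\eps$, and put $Y_i:=\sum_jy_{ij}$.
Then $p$ and
\begin{equation}\label{eq:rec}
x_{ij}:=\min\Big\{1,\frac{\ip{p,w_i}}{Y_i}\Big\}\,\frac{y_{ij}}{p_j}
\end{equation}
form an $\eps$-equilibrium of the original market.
\end{lemma}

\begin{algo}[\emph{Path-following for the linear exchange market}]\label{alg:market}
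Start from the explicit state at cap $1$.
Repeat $K:=\lceil\kappa^{-1}\ln(12n/\eps)\rceil$ times: multiply the cap by $e^\kappa$, build the network above, and replace the state by the output of Algorithm~\ref{alg:box}.
Return $p$ and the allocation \eqref{eq:rec}.
\end{algo}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that all calls to Proposition~\ref{pr:solve} succeed.
Then the output is an $\eps$-equilibrium by Lemmas~\ref{le:stage} and~\ref{le:rec}.

All caps are at most $24n/\eps$, so $m\Phi/\eta\le(m/\eps)^{O(1)}$ in every stage.
By Theorem~\ref{th:box}, the total number of Newton steps is $O(\varphi^{-15}\sqrt n\ln^2(m/\eps))$.

A stage changes $\ln p_j$ by less than $4\kappa$, so all prices lie between $e^{-4\kappa K}\ge(\eps/(24n))^4$ and $24n/\eps$.
All rates lie in $[\theta/(16n),1]$.
Together with Theorem~\ref{th:box}, this shows that all weight ratios, and $1/\delta$, are at most $(m/\eps)^{O(1)}$.
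The graphs have $O(m)$ arcs, and $1/\lambda=O(\ln^6(3m))$.
By Proposition~\ref{pr:solve}, each step thus costs $m\log^{O(1)}(m/\eps)$ operations, with failure probability any fixed power of $\eps/m$.
A union bound over the steps completes the proof.
\end{proof}

\section{Discussion}\label{sec:disc}
We have solved the linear exchange market by a sequence of Eulerian Laplacian systems.
Up to logarithms, the resulting bound equals the one that Lee and Sidford \cite{LS} obtained for minimum-cost flow.

Eaves \cite{Eaves} solved the market by complementary pivoting.
Polynomial time was first obtained by Jain \cite{Jain}, who applied the ellipsoid method to a convex formulation also found by Nenakov and Primak \cite{NP}.
Ye \cite{Ye} gave the $O(n^4\log(1/\eps))$ interior-point method.
Devanur, Garg and V\'egh \cite{DGV} found a convex program with linear constraints.
General-purpose interior-point methods that run in matrix multiplication time \cite{LSZ} are natural candidates for such programs, but their bounds are at least quadratic even on sparse input.
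Combinatorial algorithms compute exact equilibria \cite{DM,DGM}, and one of them is strongly polynomial \cite{GV}.
Their running times are polynomials of considerably higher degree, as are those of the ascending-price methods in \cite{BGH}.
Auction algorithms \cite{GK} depend polynomially on $1/\eps$.

Several of our tools come from earlier work.
The treatment of a nonsymmetric inclusion in the local norm of a barrier is taken from \cite{TSL}.
For linear complementarity problems, the inequality behind \eqref{eq:firm} goes back to \cite{KMY}; see \cite{MVV} for a recent use of locally reweighted norms beyond the monotone case.
Laplacian solvers were brought into interior-point methods in \cite{DS}.
The leverage-score weights, the exponents $1\pm\varphi$, the mixed norm and the $\cosh$ potential are adapted from \cite{LS,BLSS}.
We reprove what we need of them, since here monotonicity replaces primal-dual orthogonality.
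Boxes in logarithmic coordinates were used for matrix scaling in \cite{CMTV}.
The tax and subsidy resemble the damping used for stationary distributions in \cite{CKPPSV}.
Lemma~\ref{le:comp} is a quantitative form of the gross substitutes argument of \cite{ABH}.
What is new, to our knowledge, is the homogeneous barrier path with Eulerian Newton systems, and its combination with the price-cap homotopy.

The result has limitations.
It concerns approximate equilibria in the real-number model, and we claim no improvement for exact equilibria or for bit complexity.
The logarithmic factors are large, and we have not tested the method numerically.
It remains open whether the exchange market, like the Fisher market, can be solved in almost-linear time.

\section{Appendix: The proofs of technical results}\label{sec:app}

\subsection{The proof of Lemma~\ref{le:init}: The initial point}
Put $D:=\varphi^{-5}$.
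Since $y^0\ge(\Phi/\kappa)f$ and $s^0\ge\kappa$, we have $\omega\ge f$.
This gives the lower bounds on $\omega$.

We have $\sum_ef_e\le2nD+3$, and the flow added to cancel imbalances is at most $2\Phi$.
As $s^0\le9\kappa$,
\[
\nu\le n+9(2nD+3)+18\kappa\le20nD .
\]
Hence $(m\nu)^\varphi\le(20m^2\varphi^{-5})^\varphi\le2$ by \eqref{eq:par}.

At the initial point $q=\one$, so $c=(t_0\omega)^{1-\varphi}/(s^0)^2$.
Each floor has conductance at least $(t_0D)^{1-\varphi}/(16\kappa^2)$.
The ends of an ordinary switch $e$ are joined by a path of at most two floors, whose resistance bounds the effective resistance of $e$.
Therefore
\[
\sigma_e\le32(\omega_e/D)^{1-\varphi}\le32(mD)^\varphi\,\omega_e/D\le64\,\omega_e/D .
\]
For a floor or a ceiling, $\sigma_e\le1\le\omega_e/D$.
Thus $|\chi_e|=\ln(1+\sigma_e/\omega_e)\le64/D$ for all $e$. \qed

\subsection{The proof of Lemma~\ref{le:dir}: The Newton direction}
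Write $\xi:=\xi(d)$.
If $e$ is the floor of $v$, then $|d_v|=s_e|\xi_e|\le|\xi_e|$.

For every switch, $c_e(\Delta_ed)^2=(\hat y_es_e)^{1-\varphi}\xi_e^2$, and $\hat ys=t\tau\exp(\chi)$.
By \eqref{eq:lev} and $\sigma\le\tau$,
\[
\tau_e^{1-\varphi}\xi_e^2\le\exp(2\kappa)\,\tau_e\sum_f\tau_f^{1-\varphi}\xi_f^2 .
\]
Since $(\tau_e/\tau_f)^\varphi\le(m\nu)^\varphi\le2$, \eqref{eq:cent} gives $\xi_e^2\le2\exp(7\kappa)\norm{\xi}_\pi^2\le4\norm{\xi}_\pi^2$.
Next, \eqref{eq:mono} gives
\[
\norm{d}_L^2\ge\sum_{e\in\Sc}\frac{y_e}{s_e}(\Delta_ed)^2=t\norm{\xi}_\pi^2 .
\]
This proves \eqref{eq:sup}.

Now let $d$ solve \eqref{eq:cons}.
The identity $A+\Xi=h$ restates \eqref{eq:xi}.
Pair \eqref{eq:cons} with $d$ and use $y\,\Delta d=-t\pi\xi$. By \eqref{eq:mono},
\[
t\ip{\alpha(d),\xi}_\pi=\ip{d,L_Fd}\ge0 .
\]
So $\ip{A,\Xi}_\pi\ge0$, and expanding $\norm{A+\Xi}_\pi^2$ gives the first part of \eqref{eq:firm}.
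Finally,
\[
\norm{d}_L^2=\ip{d,b}=(1-\varphi^2)\,t\ip{h,\Xi}_\pi\le t\norm{h}_\pi^2 .
\]
\qed

\subsection{The proof of Theorem~\ref{th:key}: The key estimate}
Let $d$ solve \eqref{eq:cons}.
Write $\alpha:=\alpha(d)$ and $\xi:=\xi(d)$, take $A$ and $\Xi$ from Lemma~\ref{le:dir}, and put $g:=A-\Xi=h-2\Xi$.

\emph{Step 1: The exact direction.}
By \eqref{eq:sup} and \eqref{eq:firm}, $\norm{\Xi}_\infty\le2\norm{h}_\pi\le2\varphi^2\lambda$ and $\norm{g}_\pi\le\norm{h}_\pi$. Hence
\begin{equation}\label{eq:g}
\tn{g}\le(1+4\varphi^2)\lambda,\qquad\tn{\alpha}+\tn{\xi}=O(\lambda).
\end{equation}
From the definitions of $A$ and $\Xi$,
\begin{equation}\label{eq:ids}
\alpha+\xi=h+\varphi g,\qquad(1-\varphi)\alpha-(1+\varphi)\xi=(1-\varphi^2)g .
\end{equation}

\emph{Step 2: The error of the linear solver.}
On a floor we have $\pi_e\ge1$ and $y_e=t\pi_e/s_e\ge t\pi_e$.
In particular $H\ge t$, and so $\delta\le\varphi^{15}$.

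By Lemma~\ref{le:dir}, $\norm{\xi(\tilde d-d)}_\pi\le\delta\norm{h}_\pi\le\delta/2$.
Thus $\tn{\xi(\tilde d-d)}\le\varphi^{-2}\delta$ and $\norm{\tilde d-d}_\infty\le\delta$.
Since $L\tilde d-b=L(\tilde d-d)$, we get $\norm{R}_1\le2H\delta=2\varphi^{15}t$.
As $R$ is supported on the floors, $\tn{R/y}\le\varphi^{-2}\norm{R}_1/t\le2\varphi^{13}$.

With $\alpha':=\alpha(\tilde d)+R/y$ and $\xi':=\xi(\tilde d)$, we conclude that
\begin{equation}\label{eq:inexact}
\tn{\alpha'-\alpha}+\tn{\xi'-\xi}=O(\lambda^2),\qquad\norm{\tilde d}_\infty=O(\lambda).
\end{equation}

\emph{Step 3: Feasibility and linearization error.}
The proportional flows are linear in $z$.
Without the term $R$, the net outflow of $v\in V$ after the step would therefore be exactly $(L\tilde d-b)_v$.
The term $R$ cancels it.
Conservation at $o$ follows from conservation at the other nodes.

Next, by \eqref{eq:GN} and the mean value theorem,
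\[
\frac{\hat y_e^+}{\hat y_e}=1+\frac{\alpha'_e}{1+\tilde d_{e^-}},\qquad
\frac{s_e^+}{s_e}=1+\frac{\ln(1+\tilde d_{e^+})-\ln(1+\tilde d_{e^-})}{s_e}=1+\frac{\xi'_e}{1+\vartheta_e},
\]
where $|\vartheta_e|\le\norm{\tilde d}_\infty$.
All entries of $\alpha'$, $\xi'$ and $\tilde d$ are $O(\lambda)$, so $(z^+,y^+)$ is interior.
The logarithms of the two ratios are $(1+O(\lambda))\alpha'_e$ and $(1+O(\lambda))\xi'_e$.
The local norm is monotone in the absolute values of the entries.
Hence \eqref{eq:g} and \eqref{eq:inexact} give
\[
\tn{\ln(\hat y^+/\hat y)-\alpha}+\tn{\ln(s^+/s)-\xi}=O(\lambda^2).
\]
Put $k:=\ln(c^+/c)$. By \eqref{eq:ids}, with errors measured in the local norm,
\begin{equation}\label{eq:logs}
\ln\frac{\hat y^+s^+}{\hat ys}=h+\varphi g+O(\lambda^2),\qquad k=(1-\varphi^2)g+O(\lambda^2).
\end{equation}
In particular $\norm{k}_\infty\le\kappa$.

\emph{Step 4: The change of the weights.}
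For $\vartheta\in[0,1]$, let $\sigma'$, $\Pi'$ and $\tau':=\sigma'+\omega$ correspond to the conductances $c\exp(\vartheta k)$.
By \eqref{eq:lev} and \eqref{eq:cent}, $\norm{\ln(\tau'/\pi)}_\infty\le7\kappa$.
By \eqref{eq:levfacts},
\[
\ln(\tau^+/\tau)=\bar Jk,\qquad\bar J:=\int_0^1J\,d\vartheta,\qquad J:=\operatorname{diag}(\tau')^{-1}\big(\operatorname{diag}(\sigma')-\Pi'\circ\Pi'\big).
\]
The entrywise square $\Pi'\circ\Pi'$ is positive semidefinite.
Its entries are nonnegative and its row sums are $\sigma'$.
Hence $0\preceq\operatorname{diag}(\sigma')-\Pi'\circ\Pi'\preceq\operatorname{diag}(\tau')$.
So $J$ is self-adjoint for $\ip{\cdot,\cdot}_{\tau'}$, with spectrum in $[0,1]$.

Let $M:=\varphi\,\mathrm{Id}-(1-\varphi^2)J$. Its spectrum lies in $[-(1-\varphi),1-\varphi]$. For every $g'\in\R^\Sc$ we thus have
\[
\norm{Mg'}_\pi\le\exp(7\kappa)(1-\varphi)\norm{g'}_\pi .
\]
For the maximum norm, the Cauchy--Schwarz inequality and \eqref{eq:levfacts} give
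\[
\Big|\sum_f\Pi_{ef}'^2g'_f\Big|\le\sqrt{\sigma'_e}\,\Big(\sum_f\sigma'_e\sigma'_fg_f'^2\Big)^{1/2}\le\tau'_e\norm{g'}_{\tau'}\le2\tau'_e\norm{g'}_\pi .
\]
Also $|\varphi-(1-\varphi^2)\sigma'_e/\tau'_e|\le1-\varphi$. Therefore
\[
\norm{Mg'}_\infty\le(1-\varphi)\norm{g'}_\infty+2\norm{g'}_\pi\le(1-\varphi+2\varphi^2)\tn{g'}.
\]
Averaging over $\vartheta$, the matrix $\bar M:=\varphi\,\mathrm{Id}-(1-\varphi^2)\bar J$ has operator norm at most $1-\varphi+O(\varphi^2)$ for $\tn{\cdot}$.
Consequently $\bar J$ has operator norm at most $2$.

\emph{Step 5: Conclusion.}
By \eqref{eq:logs} and Step~4,
\[
\chi^+-\chi=h+\bar Mg+\frac{\varphi^{10}}{\sqrt\nu}\one+O(\lambda^2).
\]
By \eqref{eq:cent}, the third term has local norm at most $2\varphi^8=2\varphi^2\lambda$.
With \eqref{eq:g} we obtain $\tn{\chi^+-\chi-h}\le(1-\varphi+O(\varphi^2))\lambda$.
This implies \eqref{eq:key} when $c_0$ is small enough. \qed

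\subsection{The proof of Theorem~\ref{th:box}: The worst-case iteration-complexity}
\emph{Centrality.}
Put $\Psi(\chi):=\sum_e\cosh(\varphi^{-4}\chi_e)$ and $\Psi_0:=6|\Sc|\varphi^{-2}\sqrt\nu$, and note that $|\Sc|\le3m$.
We show by induction that every iterate is interior and has $\Psi(\chi)\le2\Psi_0$.
Such an iterate is centered, because
\[
\norm{\chi}_\infty\le\varphi^4\ln(4\Psi_0)=O(\varphi^3)\le\kappa .
\]
At the start, $\Psi(\chi)\le2|\Sc|$ by Lemma~\ref{le:init}.

Consider one step.
By Theorem~\ref{th:key}, the new pair is interior and $\tn{\chi^+-\chi}\le2\lambda$.
So $\Psi(\chi^+)\le\exp(2\varphi^2)\Psi(\chi)\le2\Psi(\chi)$, which settles the case $\Psi(\chi)\le\Psi_0$.

Now let $\Psi(\chi)>\Psi_0$, and let $\tn{\cdot}_*$ be the dual of the local norm.
By the choice of $h$ and by \eqref{eq:key},
\[
\ip{\Gamma,\chi^+-\chi}\le-\lambda\tn{\Gamma}_*+(1-\varphi/2)\lambda\tn{\Gamma}_*=-\tfrac12\varphi\lambda\tn{\Gamma}_* .
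\]
By the mean value theorem, $\Psi(\chi^+)-\Psi(\chi)=\varphi^{-4}\ip{\sinh(\varphi^{-4}\chi'),\chi^+-\chi}$ for some $\chi'$ on the segment from $\chi$ to $\chi^+$.
Since $\norm{\tilde\chi-\chi}_\infty\le\lambda$, we have $\norm{\chi'-\tilde\chi}_\infty\le3\lambda$.
Hence, entrywise,
\[
|\sinh(\varphi^{-4}\chi')-\Gamma|\le6\varphi^2\cosh(\varphi^{-4}\tilde\chi)\le6\varphi^2(|\Gamma|+1).
\]
The local norm does not depend on the signs of the entries. Therefore
\begin{equation}\label{eq:pot}
\Psi(\chi^+)-\Psi(\chi)\le\varphi^{-4}\lambda\Big[-\tfrac12\varphi\tn{\Gamma}_*+12\varphi^2\big(\tn{\Gamma}_*+|\Sc|\big)\Big].
\end{equation}
Testing $\Gamma$ against its sign vector and using \eqref{eq:cent}, we get
\[
\tn{\Gamma}_*\ge\frac{\norm{\Gamma}_1}{\tn{\one}}\ge\frac{\Psi(\tilde\chi)-|\Sc|}{2\varphi^{-2}\sqrt\nu}\ge\frac{\Psi(\chi)/2-|\Sc|}{2\varphi^{-2}\sqrt\nu}\ge|\Sc| .
\]
So the right-hand side of \eqref{eq:pot} is nonpositive, and the induction is complete.

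\emph{Number of steps.}
The algorithm stops after at most $\lceil\varphi^{-10}\sqrt\nu\ln(2\nu\Phi/\eta)\rceil$ steps.
By Lemma~\ref{le:init} this is the stated bound.
At termination, $\ip{y,s}\le2t\nu\le\eta$ by \eqref{eq:cent}.

\emph{Size of the numbers.}
Throughout, $\eta/(4\nu)\le t\le\Phi$.
Since $F$ is a circulation,
\[
\sum_eF_e(\ln q_{e^+}-\ln q_{e^-})=0 .
\]
Each bracket is at most $8\kappa$.
On a switch it equals $s_e-s_e^0$, which is at most $-\kappa/2$ when $s_e\le\kappa/2$.
So the switches with $s_e\le\kappa/2$ carry at most $16$ times the total flow of all other arcs.
By \eqref{eq:cent}, the switches with $s_e>\kappa/2$ carry at most $4t\nu/\kappa$ in total.
It follows that
\[
\sum_ey_e\le17(\Phi+4t\nu/\kappa)\le85\,\Phi\nu/\kappa .
\]
We also have $y_es_e\ge t/(2m)$ and $s_e\le1$.
These inequalities bound $y_e$ and $s_e$ from both sides.
The bounds on $c_e$, $H$ and $\delta$ follow from their definitions. \qed

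\subsection{The proof of Lemma~\ref{le:comp}: The comparison principle}
Put $\psi:=\ln(z'/z)$ and suppose that $\max_v\psi_v>\mu+\kappa$.
At most $n-1$ entries of $\psi$ lie in $[\mu+\kappa/2,\mu+\kappa]$.
This interval therefore contains an open interval $(b,b+g)$ of length $g:=\kappa/(2n)$ that contains no entry of $\psi$.
The set $S:=\{v\mid\psi_v\ge b+g\}$ is nonempty and contained in $T$, and $\psi_v\le b$ for $v\notin S$.

Summing \eqref{eq:bal} over $S$ gives
\begin{equation}\label{eq:cut}
|S|+\sum_{j\in G}k_jp_j+y_{\rm in}-y_{\rm out}-\sum_{j\in S}\ell_j+\sum_{v\in S}r_v=0,
\end{equation}
where
\[
y_{\rm in}:=\sum_{i\notin S,\,j\in S}y_{ij},\qquad y_{\rm out}:=\sum_{i\in S,\,j\notin S}y_{ij},\qquad k_j:=\sum_{i\in S}a_{ij}-[j\in S].
\]
The same identity holds for $X'$.
We have $k_j\le0$ for $j\in S$ and $k_j\ge0$ for $j\notin S$.
Hence $\sum_jk_jp'_j\le e^b\sum_jk_jp_j$.
Substituting \eqref{eq:cut} for both states and dropping terms of favorable sign, we get
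\begin{equation}\label{eq:cut2}
(e^b-1)|S|\le y'_{\rm in}+\frac\eta\kappa+e^b\Big(y_{\rm out}+\sum_{j\in S}\ell_j+\frac\eta\kappa\Big).
\end{equation}
Every flow on the right has slack at least $g$ in its own state:
\begin{itemize}
\item if $i\notin S$ and $j\in S$, then $s'_{ij}=s_{ij}+\psi_j-\psi_i\ge g$;
\item if $i\in S$ and $j\notin S$, then $s_{ij}=s'_{ij}+\psi_i-\psi_j\ge g$;
\item if $j\in S$, then $\ln(P/p_j)\ge\ln(P/P')+\psi_j\ge-\mu+b+g\ge g$.
\end{itemize}
Both gaps are at most $\eta$, so $y'_{\rm in}\le\eta/g$ and $y_{\rm out}+\sum_{j\in S}\ell_j\le\eta/g$.
Since $e^b\le2$, the right-hand side of \eqref{eq:cut2} is at most
\[
3(2n+1)\eta/\kappa\le9n\eta/\kappa<\kappa/2 .
\]
The left-hand side is at least $b\ge\kappa/2$, a contradiction. \qed

\subsection{The proof of Lemma~\ref{le:stage}: One stage}
By Theorem~\ref{th:box}, the sum of flow times slack over all switches is at most $\eta$.
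So the output state $X$ has gap at most $\eta$.
Moreover, the switches with slack at least $\kappa$ carry at most $\eta/\kappa$ in total.
Recall that $z^0\le\bar z\le e^\kappa z^0$.

Apply Lemma~\ref{le:comp} to the ordered pair $(\bar X,X)$ with $\mu=\kappa$.
On $T$ we have $q_v>1$, so the floors of these nodes have slack at least $4\kappa$.
Since $r_v^+$ is at most the floor flow of $v$, we get $\sum_{v\in T}r_v^+\le\eta/\kappa$.
The condition on $\bar r$ holds because $\bar X$ is accurate.
Hence $z\le e^{2\kappa}\bar z$, and so $\ln q\le3\kappa$.

Next apply the lemma to $(X,\bar X)$ with $\mu=0$.
Now $z_v<\bar z_v$ on $T$, so the ceilings of these nodes have slack at least $3\kappa$.
Since $r_v^-$ is at most the ceiling flow of $v$, we get $\sum_{v\in T}r_v^-\le\eta/\kappa$.
Hence $\bar z\le e^\kappa z$, and so $\ln q\ge-\kappa$.

All floors and ceilings therefore have slack at least $\kappa$.
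Thus $\norm{r}_1\le\eta/\kappa$, and $X$ is accurate. \qed

\subsection{The proof of Lemma~\ref{le:rec}: Equilibrium recovery}
Summing all equations in \eqref{eq:bal} gives
\[
\sum_j\theta_jp_j+\sum_j\ell_j=n+\sum_vr_v\le2n .
\]
So $\norm{p}_1\le2n/\theta\le P/3$.
Hence $\ln(P/p_j)\ge1$ and $\ell_j\le\eta$ for all $j$.
Since $\eta\le\eta/\kappa\le1/4$,
\[
\sum_iy_{ij}=p_j+\ell_j-1-r_j\le p_j ,
\]
which gives $\sum_ix_{ij}\le1$.

The endowments omitted from $a$ are worth at most $\theta\norm{p}_1/(8n)\le1/4$ to each agent.
Therefore $Y_i\ge\frac12+(1-\theta)\ip{p,w_i}$, and
\[
(1-\theta)\ip{p,w_i}\le\ip{p,x_i}=\min\{Y_i,\ip{p,w_i}\}\le\ip{p,w_i}.
\]

Finally, $u_{ij}/p_j=\exp(-s_{ij})/\beta_i$ whenever $u_{ij}>0$.
So the best utility that agent $i$ can afford is at most $\ip{p,w_i}/\beta_i$.
On the other hand,
\[
\sum_j\frac{u_{ij}y_{ij}}{p_j}\ge\frac1{\beta_i}\sum_jy_{ij}(1-s_{ij})\ge\frac{Y_i-\eta}{\beta_i}\ge(1-2\eta)\frac{Y_i}{\beta_i}.
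\]
Scaling as in \eqref{eq:rec} gives
\[
\ip{u_i,x_i}\ge(1-2\eta)\frac{\ip{p,x_i}}{\beta_i}\ge(1-2\eta)(1-\theta)\frac{\ip{p,w_i}}{\beta_i}\ge(1-\eps)\frac{\ip{p,w_i}}{\beta_i}.
\]
\qed

\end{document}
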